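# Strong Polynomial Delay Enumeration of the Models of a DNF Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the task of listing without repetition the models of a formula in disjunctive normal form (DNF) with $n$ variables and $m$ terms. An algorithm has *strong polynomial delay* if, after polynomial preprocessing, the time between two outputs is polynomial in $n$ alone. The *DNF Enumeration Conjecture* of Capelli and Strozecki asserts that no such algorithm exists.

We refute this conjecture. Our algorithm is deterministic, uses polynomial memory, and lists the models in lexicographic order with delay $O(n\log^2(mn))$, which is always $O(n^3)$.

We then deduce a delay of $O(k^3)$ for $k$-DNF, where the known bound was exponential in $k$. We also obtain strong polynomial delay for nondeterministic automata, ambiguous context-free grammars, and structured DNNF circuits. All results are unconditional.

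## 1 Introduction

Given a DNF formula $D$ with $n$ variables and $m$ terms, the *models* of $D$ are the assignments that satisfy at least one term. We want to list each of them exactly once. The cost of an algorithm is split into a *preprocessing time*, spent before any output, and a *delay*, which bounds the wait for each further output. Since $m$ can be exponential in $n$, a delay polynomial in the formula can be exponential in the size of a model. This motivates the notion of *strong polynomial delay* [8]: preprocessing polynomial in the input, and delay polynomial in the size of one solution.

Strong polynomial delay is well understood for sets built from products and *disjoint* unions. Examples are the models of structured deterministic DNNF circuits [3] and the words of a given length accepted by an unambiguous automaton [5]. When unions may overlap, the known general bounds depend on the input. For instance, the words of length $\ell$ of a nondeterministic automaton with transition set $\Delta$ can be listed with delay $O(\ell|\Delta|)$ [2, 13].

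DNF formulas are the simplest case of overlapping unions. In 2018, Capelli and Strozecki [8] made the *DNF Enumeration Conjecture*: their models cannot be listed with strong polynomial delay (see also [15, Section 5.1]). They achieved strong polynomial delay for monotone formulas. For $k$-DNF they achieved delay $O(k^{3/2}4^k)$, and asked whether a polynomial or even subexponential dependence on $k$ is possible. For general formulas they obtained average delay $O(nm^{1-\log_3 2})$, and later worst-case delay $m^{1-\log_3 2}\,n^{O(1)}$ [9]. To our knowledge, the exponent $1-\log_3 2\approx 0.369$ has not been improved since.

**Contributions.** Our main result is that the conjecture is false (Theorem 5.1). The models of any DNF can be listed in lexicographic order with delay $O(n\log^2(mn))\subseteq O(n^3)$, with polynomial preprocessing and memory.

The algorithm lets outputs pay for background work, an idea that Amarilli, Dziadek and Segoufin [4] use to enumerate the infixes of a dynamic word. They fix a threshold $p$ and remember only the $\le p$ first occurrences of a letter after a position. If the letter is *rare*, this is complete information. If it is *frequent*, there are enough outputs to pay for a *background traversal* of a list too long to be read between two outputs. We similarly keep the $\le p$ first prefixes of models after a given word, with $p$ now polynomial. Paying for hidden work with outputs has older forms, for instance in [16] and in the $k$-DNF algorithm of [8].

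Background work only moves a cost around, so we must also reduce it. The new step is to test $2p$ candidate prefixes against all terms in time nearly linear in $p$, instead of $mp$. We hash the candidates by a linear map, which turns each term into an affine subspace. Such a subspace is either small or has a small Fourier support, so a single Walsh–Hadamard transform handles all the large ones.

We give two further results. First, $k$-DNF formulas admit delay $O(k^3)$ (Theorem 6.1), which answers the question of [8]. Second, replacing the transform by matrix multiplication gives strong polynomial delay for automata, grammars and structured DNNF, with no unambiguity assumption (Theorem 7.2 and Corollary 7.3).

Several of our tools come from earlier work. Extending prefixes one bit at a time is classical backtrack search [14]. Recovering a sparse result from hashed copies is standard in sparse transforms [11]. The version closest to ours is the reduction from sparse to dense matrix products of Abboud, Bringmann, Fischer and Künnemann [1]. Linear hashing of DNF terms is used in approximate counting [10], and rectangle covers of DNNF circuits are used for lower bounds [7]. Williams [17] uses rectangular matrix products to evaluate circuits on all $2^n$ inputs, whereas we must pay only for the models.

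**Paper structure.** Section 2 fixes the problem and the model. Section 3 reduces enumeration to a filtering task, and Section 4 presents the hashing tools. We treat DNF in Section 5, $k$-DNF in Section 6, and circuits in Section 7. Section 8 discusses the scope of the method and Section 9 concludes. Three proofs are sketched in the text and given in full in the appendix.

## 2 Preliminaries and Problem Statement

We assume $n\ge2$. We view an assignment both as a word of $\{0,1\}^n$ and as a vector of $\mathbb F_2^n$. Words of equal length are ordered lexicographically. For $S\subseteq\{0,1\}^n$, we write $\mathrm{Pre}_i(S)$ for the set of length-$i$ prefixes of its words, and $\mathbf 1_S$ for its indicator function. The *$\le p$ first* elements of a set are its $p$ smallest ones, or all of them if there are fewer.

A *cylinder* is the set of words of length $n$ having a given prefix. The usual dyadic decomposition writes any lexicographic interval $[z,z']$ as a union of at most $2n$ cylinders, in time $O(n^2)$.

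**Formulas.** A *term* is a word of $\{0,1,*\}^n$. It denotes the *subcube* of the words obtained by filling in its stars, and its other positions are its *literals*. A *DNF* is a set of $m\ge1$ distinct terms, and its *models* are the words in the union of their subcubes. It is a *$k$-DNF* if each term has at most $k$ literals. Since $m\le3^n$, we have $\log(mn)=O(n)$.

**Example 2.1.** The DNF with terms $0{*}{*}$, ${*}0{*}$ and ${*}{*}0$ has seven models, namely all words except $111$. Listing each term separately would produce twelve outputs.

**Enumeration.** We work on a RAM with unit-cost arithmetic and bitwise operations on cells of logarithmic size. As in [8], the machine has an *output array* of $n$ cells, and one instruction declares its content to be the next solution. This convention matters only in Section 6, where the delay can be less than $n$. We measure three costs, all in the worst case.

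- **Preprocessing:** the time spent before the enumeration phase.
- **Delay:** the time, during that phase, until the next output or until termination.
- **Memory:** the number of cells used over both phases.

All our algorithms are deterministic, and all numbers they handle fit in $O(1)$ cells. Charging operations by their bit length, as [8] does for arithmetic, would therefore not affect strong polynomial delay.

## 3 Windows and Background Computation

This section reduces the enumeration of a set $S\subseteq\{0,1\}^n$ to testing many prefixes at once. Fix a *threshold* $p\ge n$. The following procedure finds the $\le p$ first words of $S$ that are at least $z$, by keeping a *window* $W_i$ of at most $p$ prefixes.

> **NextBlock**$(z)$
>
> 1. Let $W_0$ consist of the empty word.
> 2. For $i=1,\dots,n$:
>    - let $C_i=\{u0,u1: u\in W_{i-1}\}$ be the sorted list of *candidates*;
>    - let $I_i=[z,\ u1^{n-i+1}]$, where $u=\max W_{i-1}$;
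>    - compute $E_i=\mathrm{Pre}_i(S\cap I_i)$, and return the empty list if $E_i=\emptyset$;
>    - let $W_i$ be the $\le p$ first elements of $E_i$.
> 3. Return $W_n$.

**Claim 3.1.** *Let $S'=\{x\in S:x\ge z\}$. At every iteration we have $E_i\subseteq C_i$, and the $\le p$ first elements of $E_i$ are those of $\mathrm{Pre}_i(S')$.*

*Proof.* For $i=1$ we have $E_1=\mathrm{Pre}_1(S')\subseteq\{0,1\}=C_1$.

Let $i>1$. A word of $\mathrm{Pre}_i(S')$ is in $E_i$ iff its prefix of length $i-1$ is at most $\max W_{i-1}$. By induction, this holds iff that prefix is in $W_{i-1}$. Hence $E_i\subseteq C_i$, and $E_i$ is an initial segment of $\mathrm{Pre}_i(S')$.

If $|W_{i-1}|<p$, then $W_{i-1}=\mathrm{Pre}_{i-1}(S')$, so $E_i=\mathrm{Pre}_i(S')$. Otherwise $|E_i|\ge p$, because each word of $W_{i-1}$ has an extension in $E_i$. ∎

The upper endpoint of $I_i$ is what ensures that $E_i$ has no element outside the candidates. This will let us hash $E_i$ without creating false positives.

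A *filter of cost* $F\ge p$ is a procedure that, at each iteration, marks the elements of $E_i$ in the list $C_i$ within $F$ steps. It may keep data from one iteration to the next.

**Proposition 3.2.** *Given a filter of cost $F$, we can list $S$ in lexicographic order with preprocessing $O(nF)$ and delay $O(nF/p)$. The memory is $O(np)$ plus that of the filter.*

*Proof.* Store each candidate as its last bit and a pointer to its parent. Apart from the filter, an iteration then takes time $O(p+n)$, and spelling out $W_n$ takes time $O(np)$. So NextBlock takes at most $cnF$ steps for some constant $c$.

The preprocessing computes the block NextBlock$(0^n)$. Given a block, we distinguish two cases.

- *Rare case:* the block has fewer than $p$ words, or it ends with $1^n$. By Claim 3.1 it contains all remaining solutions. We output it and stop.
- *Frequent case:* otherwise, let $z$ be the successor of its last word. We output the $p$ words of the block, and after each one we run $\lceil cnF/p\rceil$ steps of NextBlock$(z)$ in the background. The next block is therefore ready when the current one is exhausted.

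Writing an output costs $O(n)\subseteq O(nF/p)$. Only two blocks are stored at any time. ∎

## 4 Linear Hashing and Recovery of Sparse Functions

Both of our filters compute functions that vanish outside a known set, and they do so from hashed copies. We give the two lemmas needed for this.

Given sets $U_1,\dots,U_r\subseteq\mathbb F_2^\ell$, a *pair* is a two-element subset of one of the $U_\rho$, counted separately for each $\rho$. A pair $\{x,x'\}$ *collides* under a map $h$ if $h(x)=h(x')$.

**Lemma 4.1.** *Given nonempty sets $U_1,\dots,U_r\subseteq\mathbb F_2^\ell$ of total size $t$, and given $d\ge1$, we can compute a linear map $h:\mathbb F_2^\ell\to\mathbb F_2^d$ under which at most a fraction $2^{-d}$ of the pairs collide. This takes time $O(t\ell d)$ and memory $O((t+d)\ell)$.*

*Proof sketch.* By the method of conditional expectations, each coordinate of $h$ can be chosen to separate half of the pairs that still collide. See Appendix A. ∎

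For $\mu:\mathbb F_2^\ell\to\mathbb N$, the *hashed table* $h_*\mu$ is the array of $2^d$ entries defined by
$$h_*\mu(y)=\sum_{x:\,h(x)=y}\mu(x).$$
In all our uses, $2^d$ and these entries are polynomial in the input size.

**Lemma 4.2.** *For $1\le\rho\le r$, let $U_\rho\subseteq Z_\rho\subseteq\mathbb F_2^\ell$ with $|U_\rho|\le2^{d-1}$. Let $\mu_\rho$ be a function that vanishes outside $Z_\rho$ and whose values on $Z_\rho\setminus U_\rho$ are known. Let $h$ be given by Lemma 4.1 for the nonempty sets $U_\rho$. From the tables $h_*\mu_\rho$, we can determine at least half of the $t=\sum_\rho|U_\rho|$ unknown values, in time $O(\ell\sum_\rho|Z_\rho|+r2^d)$.*

*Proof.* There are at most $t2^{d-2}$ pairs, so at most $t/4$ of them collide. Thus at least $t/2$ elements are in no colliding pair. For such an element $x\in U_\rho$ we have
$$\mu_\rho(x)=h_*\mu_\rho(h(x))-\sum_{x'\in Z_\rho\setminus U_\rho,\ h(x')=h(x)}\mu_\rho(x').$$
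We evaluate $h$ on each element of each $Z_\rho$ in time $O(\ell)$, by adding columns of its matrix. We subtract the known values from the tables, and count the unknown elements sent to each entry. Each entry with count one then gives an unknown value. ∎

A *round* consists of choosing $h$, computing the hashed tables, and applying Lemma 4.2. All values are known after at most $1+\log_2t$ rounds. Only the computation of the tables depends on the application.

## 5 Enumeration Algorithm for DNF Formulas

We can now state our main result.

**Theorem 5.1.** *The models of a DNF with $n$ variables and $m$ terms can be listed in lexicographic order with preprocessing $O(m^2n^3\log^2(mn))$, memory $O(m^2n^3)$, and delay $O(n\log^2(mn))$. In particular, the delay is $O(n^3)$ and the DNF Enumeration Conjecture is false.*

We first explain how to add up affine subspaces (Section 5.1), and then build the filter (Section 5.2).

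### 5.1 Summing Affine Subspaces

An affine subspace $a+L$ is represented by the point $a$ and a basis of the linear space $L$.

**Lemma 5.2.** *Given affine subspaces $V_1,\dots,V_M$ of $\mathbb F_2^d$ and integers $c_1,\dots,c_M$, we can compute the table of $\sum_jc_j\mathbf 1_{V_j}$ with $O(d2^d+M(2^{d/2}+d^3))$ operations.*

*Proof.* We use two arrays $G$ and $H$, indexed by $\mathbb F_2^d$ and initially zero. Consider $V_j=a+L$, and let $e=\dim L$.

If $e\le d/2$, we add $c_j$ to $G[y]$ for every $y\in V_j$.

If $e>d/2$, we compute in time $O(d^3)$ a basis of $L^\perp=\{\xi:\xi\cdot v=0\text{ for all }v\in L\}$. This space has $2^{d-e}<2^{d/2}$ elements. The sum $\sum_{\xi\in L^\perp}(-1)^{\xi\cdot v}$ equals $2^{d-e}$ if $v\in L$ and $0$ otherwise. Therefore
$$\mathbf 1_{V_j}(y)=2^{-d}\sum_{\xi\in L^\perp}2^e(-1)^{\xi\cdot a}(-1)^{\xi\cdot y}.$$
We add $c_j2^e(-1)^{\xi\cdot a}$ to $H[\xi]$ for every $\xi\in L^\perp$.

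In both cases we generate the subspace by doubling a list once per basis vector, carrying the signs along. This costs $O(1)$ per element.

The desired function is now
$$y\mapsto G[y]+2^{-d}\sum_\xi H[\xi](-1)^{\xi\cdot y}.$$
The fast Walsh–Hadamard transform evaluates the last sum for all $y$ with $O(d2^d)$ integer additions and subtractions. ∎

### 5.2 Main Filtering Algorithm

Set $p=(mn)^2$ and $\lambda=\lceil2\log_2(2p)\rceil$. We build a filter of cost $O(p\lambda^2)$, which raises two challenges.

**Challenge 1: Shortening the candidates.** This budget does not even allow us to read the candidates, which have up to $n$ bits each. So we maintain a linear map $g_i:\mathbb F_2^i\to\mathbb F_2^\lambda$ that is injective on $C_i$. We store its $i$ columns, and each candidate stores its own image. We start with $C_0=W_0$ and the zero map $g_0$.

At iteration $i$, define $f:\mathbb F_2^i\to\mathbb F_2^{\lambda+1}$ by $f(ub)=(g_{i-1}(u),b)$, where $b$ is the last bit. This map is linear. It is injective on $C_i$, because $W_{i-1}\subseteq C_{i-1}$. Its columns and its values on $C_i$ are obtained in time $O(n+p)$.

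We apply Lemma 4.1 to the single set $f(C_i)$ with $d=\lambda$. There are fewer than $(2p)^2\le2^\lambda$ pairs, so none of them collides. Composing $f$ with the resulting map gives $g_i$, in total time $O(p\lambda^2)$.

**Challenge 2: Testing all candidates together.** Write $I_i$ as a union of at most $2n$ cylinders. Intersect each term with each cylinder, drop the empty intersections, and keep the first $i$ positions. In time $O(mn^2)$, this expresses $E_i$ as a union of subcubes $Q_1,\dots,Q_M$ with
$$M\le2mn=2\sqrt p.$$

Each $V_j=f(Q_j)$ is an affine subspace, whose direction is spanned by the columns of $f$ at the stars of $Q_j$. Gaussian elimination on these columns takes time $O(n\lambda)$ per subcube, hence $O(p\lambda)$ in total. Define
$$\mu=\sum_{j=1}^M\mathbf 1_{V_j}.$$
The support of $\mu$ is $f(E_i)$, which lies in $f(C_i)$ by Claim 3.1. As $f$ is injective on $C_i$, a candidate $y$ is in $E_i$ iff $\mu(f(y))>0$. So it suffices to compute $\mu$ on $f(C_i)$. We do this in rounds, with $r=1$ and $Z_1=f(C_i)$.

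Consider a round with $t\ge1$ unknown values. Take $d=\lceil\log_2t\rceil+1$, so that $2t\le2^d<4t$. Lemma 4.1 gives $h$ in time $O(t\lambda^2)$. Since $h$ is linear, $h(V_j)$ is an affine subspace, and all its points have the same number of preimages in $V_j$. Thus
$$h_*\mu=\sum_{j=1}^M2^{\dim V_j-\dim h(V_j)}\,\mathbf 1_{h(V_j)}.$$
We find the subspaces $h(V_j)$ in time $O(M\lambda^2)$. Lemma 5.2 then gives the table in time $O(t\lambda+M(\sqrt t+\lambda^3))$. Finally, Lemma 4.2 at least halves $t$, in time $O(p\lambda)$.

Initially $t\le2p$, so there are $O(\lambda)$ rounds, and the costs that depend on $t$ decrease geometrically. The total is
$$O(p\lambda^2+M\sqrt p+M\lambda^4)=O(p\lambda^2).$$
All integers involved are polynomial in $p$. The memory is $O(p\lambda+Mn)$, which is $O(np)$ because $\lambda=O(n)$.

Applying Proposition 3.2 with $F=O(p\lambda^2)$ proves Theorem 5.1. ∎

## 6 Enumeration Algorithm for $k$-DNF Formulas

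When terms are short, the delay can be made independent of $n$ as well.

**Theorem 6.1.** *Given $k\ge1$ and a $k$-DNF $D$, we can list the models of $D$ with delay $O(k^3)$. The preprocessing and memory are bounded by a polynomial in $m$ and $n$ that does not depend on $k$.*

We use the branching scheme of Capelli and Strozecki [8, Section 4]. It is expensive only when few variables remain, and at that point we switch to Theorem 5.1, whose preprocessing is done in the background.

*Proof.* If $n\le32k$, Theorem 5.1 suffices. Assume $n>32k$.

**Tasks.** A *task* is a partial assignment $\alpha$ that is consistent with some term. Its goal is to output the models that extend $\alpha$. It stores:

- the list $V$ of unassigned variables;
- the restricted $k$-DNF $D_\alpha$, written over $V$ without repeated terms;
- the at most $k$ literals by which $\alpha$ extends its parent task.

A task is *frequent* if $|V|>32k$ and *rare* otherwise. To *prepare* a rare task, we run the preprocessing of Theorem 5.1 on $D_\alpha$. To prepare a frequent task, we choose a term $T=l_1\wedge\dots\wedge l_j$ of $D_\alpha$ and list its literals. We then initialize a Gray code on the other variables of $V$. This takes time $O(|V|)$, after which the code gives each successive variable to flip in constant time [6].

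The preprocessing prepares the empty assignment and pushes it on a stack. The enumeration repeatedly pops a task and runs it.

**Running a task.** We first write its stored literals to the output array. The array then agrees with $\alpha$. Indeed, since the parent wrote its own stored literals, only the parent and its descendants have run, and they have changed only variables left unassigned by the parent.

For a rare task, we run the enumeration phase of Theorem 5.1 and copy each result to the positions $V$. The delay is $O(|V|^3)=O(k^3)$.

For a frequent task, we write $l_1,\dots,l_j$ and run the Gray code from the current content of the array. This outputs the $2^{|V|-j}$ models that extend $\alpha\wedge T$, with constant delay. The other models extending $\alpha$ are partitioned among the assignments
$$\alpha\wedge l_1\wedge\dots\wedge l_{i-1}\wedge\neg l_i\qquad(1\le i\le j).$$
Each of these leaves more than $31k$ variables unassigned. In the background, we compute their restricted formulas, discard those with no term, and prepare and push the others. By induction, every model is output exactly once.

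**The background work finishes in time.** Let $v=|V|>32k$. The number of terms of $D_\alpha$ is at most
$$2^k\sum_{i\le k}\binom vi\le(2ev/k)^k\le2^{v/4},$$
because $2ex\le2^{x/4}$ for all $x\ge32$. By Theorem 5.1, building and preparing all children therefore takes time $2^{v/2}v^{O(1)}$. This is $O(2^{v-k})$ with an absolute constant, since $v-k>31v/32$. The Gray code produces at least $2^{v-k}$ outputs, so a constant number of background steps per output is enough.

Every task has at least one output, and switching tasks costs $O(k)$. The delay is thus $O(k^3)$. The stack holds at most $nk$ tasks, which we keep in a pool of reusable slots of polynomial size. ∎

## 7 Automata, Grammars and Structured Circuits

We now move to sets that are not given as unions of few affine subspaces. The following model is a form of smooth DNNF. We identify assignments of disjoint sets of variables with their combination.

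**Definition 7.1.** A *set circuit* is an acyclic circuit in which each gate $g$ has a nonempty *scope* $X_g\subseteq\{1,\dots,n\}$ and denotes a set $S_g\subseteq\{0,1\}^{X_g}$. There are three kinds of gates.

- An *input gate* has a singleton scope and denotes a given subset of $\{0,1\}$.
- A *union gate* has two inputs with the same scope as itself, and denotes their union, which need not be disjoint.
- A *product gate* has two inputs whose scopes partition its own, and denotes their product.

The circuit denotes the set of its output gate, whose scope is $\{1,\dots,n\}$.

**Theorem 7.2.** *The set denoted by a set circuit with $m$ gates and $\sigma$ distinct scopes can be listed in lexicographic order with polynomial preprocessing and memory, and with delay $\sigma n^2\min(n,\log m)^{O(1)}$.*

**Corollary 7.3.** *The following sets can be listed with polynomial preprocessing and memory:*

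1. *the words of length $\ell$ (given in unary) of a nondeterministic automaton or context-free grammar over an alphabet $\Sigma$, with delay polynomial in $\ell$ and $\log|\Sigma|$;*
2. *the models of a structured DNNF circuit on $n$ variables, with delay polynomial in $n$.*

*Proof sketch.* The standard translations give set circuits whose scopes are intervals in the first case, and nodes of a tree in the second. See Appendix C, which also defines structured DNNF. ∎

The proof of Theorem 7.2 uses two ingredients.

**Rectangles.** A *rectangle with scope* $X$ is a nonempty set $A\times B$, where $B$ is a set of assignments of $X$ and $A$ is a set of assignments of the other variables. We need a variant of the rectangle covers of [7], in which the two sides are balanced by their cardinality.

**Lemma 7.4.** *Let $\tau\ge2$ be an integer, and consider a set circuit with at most $M$ gates that denotes a set $S$ with $|S|\le\tau^3$. In time $O(Mn\tau^2)$, we can write $S$ as a union of at most $2M$ rectangles $A\times B$ with $|A|,|B|\le\tau^2$, each having the scope of some gate.*

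*Proof sketch.* Call a gate *rare* if it denotes at most $\tau^2$ assignments, and *frequent* otherwise. Rare gates can be listed explicitly, while frequent gates occur in fewer than $\tau$ contexts. We cut the circuit between the two kinds of gates. See Appendix B. ∎

**Matrix products.** We use the following algorithm of Coppersmith.

**Theorem 7.5** ([12]; see [17, Lemma 2.3 and appendix]). *Over a prime field of size $\nu^{O(1)}$, a $\nu\times\nu^{0.1}$ matrix and a $\nu^{0.1}\times\nu$ matrix can be multiplied in time $\nu^2\log^{O(1)}\nu$.*

*Proof of Theorem 7.2.* Note that $m\ge n$. If $m\ge2^n$, the preprocessing tests all assignments and stores the solutions. Assume $m<2^n$, and set
$$M=2n(m+1),\quad \nu=(2M)^{10},\quad \tau=2M\nu,\quad K=2M\tau^2,\quad p=\tau^3/2.$$
Thus $K\nu=\tau^3$. The preprocessing finds a prime $q$ with $K<q\le2K$. By Proposition 3.2, it suffices to give a filter of cost $\sigma np\log^{O(1)}m$.

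**A circuit for $E_i$.** For each of the at most $2n$ cylinders of $I_i$, take a copy of the circuit and modify its input gates in two steps.

1. At each position fixed by the cylinder, intersect the sets with the fixed value.
2. At each position greater than $i$, replace every nonempty set by $\{0\}$.

By induction on gates, the first step intersects the denoted set with the cylinder, and the second overwrites the last $n-i$ bits of its words by zeros. The union of the copies has at most $M$ gates, has no new scope, and denotes $E=E_i0^{n-i}$.

Let $C=C_i0^{n-i}$. We have $E\subseteq C$ and $|C|\le\tau^3$, so Lemma 7.4 applies. For each of the $\sigma$ scopes, we will mark the candidates covered by the rectangles with that scope.

**One scope.** Let these rectangles be $A_j\times B_j$ for $1\le j\le J$, where $J\le2M$. The sets $A=\bigcup_jA_j$ and $B=\bigcup_jB_j$ have size at most $K$. For $a\in A$, define
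$$\mu_a=\sum_{j:\,a\in A_j}\mathbf 1_{B_j},\qquad Z_a=\{b\in B:(a,b)\in C\}.$$
All rectangles lie in $C$, so $\mu_a$ vanishes outside $Z_a$, and $Z_a$ is nonempty. The covered candidates are the $(a,b)$ with $\mu_a(b)>0$. We compute all sets $Z_a$ by radix sorting in time $O(n\tau^3)$. Their sizes sum to at most $\tau^3$.

For each power of two $s<2K$, let $R_s=\{a\in A:s/2<|Z_a|\le s\}$, so that $s|R_s|\le2\tau^3$. We recover the functions $\mu_a$ for $a\in R_s$ together, in $O(\log m)$ rounds with $2^d=2s$.

**One round.** Given $h$, the tables $h_*\mu_a$ are the rows of the product of an $|R_s|\times J$ matrix $P$ and a $J\times2s$ matrix $P'$, where
$$P[a,j]=\mathbf 1_{A_j}(a),\qquad P'[j,y]=|\{b\in B_j:h(b)=y\}|.$$
Both matrices are built in time $O(nMK)\subseteq O(n\tau^3)$. The entries of $PP'$ are at most $K$, so we may compute them modulo $q$.

Cut $P$ into groups of $\nu$ rows and $P'$ into groups of $\nu$ columns, padding with zeros. Since $J\le\nu^{0.1}$, Theorem 7.5 applies to each pair of groups. Up to a factor $\log^{O(1)}m$, the total time is at most
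$$(|R_s|+\nu)(2s+\nu)\le4\tau^3+K\nu+4K\nu+\nu^2\le10\tau^3.$$
Lemmas 4.1 and 4.2 add $O(n\tau^3\log m)$ to the cost of the round.

Summing over the rounds, the $O(\log m)$ values of $s$, and the $\sigma$ scopes gives the required cost. ∎

## 8 Discussion

**Terms with parity constraints.** The filter of Section 5 uses little about subcubes beyond their being affine.

**Claim 8.1.** *A union of $m$ affine subspaces of $\mathbb F_2^n$ can be listed with polynomial preprocessing and memory, and with delay $O(n\log^2(mn))$.*

*Proof.* Take $p=m^2n^4$. Intersecting an affine subspace with a cylinder, projecting it, and applying $f$ gives an affine subspace or the empty set. Gaussian elimination computes it in time $O(n^3+n\lambda)$. So the at most $2mn$ subspaces $V_j$ are obtained in time $O(p\lambda)$, and the rest of Section 5.2 is unchanged. ∎

**Preprocessing and memory.** Our gain concerns the delay only. The preprocessing in Theorem 5.1 is quadratic in $m$ up to logarithmic factors, whereas the larger delay of [9] can be reached after linear preprocessing. The polynomial in Theorem 7.2 has a large degree, which we have not tried to reduce. Our enumeration phase also writes to polynomially many cells, so the constant additional memory of [4] does not carry over.

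## 9 Conclusion and Future Work

We have shown that overlapping unions do not prevent strong polynomial delay for DNF formulas, automata, grammars, or structured circuits. In particular, DNF enumeration cannot separate strong polynomial delay from polynomial delay, as had been proposed in [8]. We do not settle whether another problem separates them.

Two algorithmic questions remain. The first is whether DNF formulas admit delay $O(n)$, or strong polynomial delay after linear preprocessing. The second is whether the factor $\sigma$ can be removed from Theorem 7.2, which would cover all DNNF circuits. With our approach, this would require adding up rectangles with many different scopes at once.

## References

1. A. Abboud, K. Bringmann, N. Fischer, M. Künnemann. The time complexity of fully sparse matrix multiplication. *SODA*, 2024. arXiv:2309.06317.
2. M. Ackerman, J. Shallit. Efficient enumeration of words in regular languages. *Theoretical Computer Science*, 2009.
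3. A. Amarilli, P. Bourhis, L. Jachiet, S. Mengel. A circuit-based approach to efficient enumeration. *ICALP*, 2017.
4. A. Amarilli, S. Dziadek, L. Segoufin. Constant-time dynamic enumeration of word infixes in a regular language. arXiv:2602.14748, 2026.
5. M. Arenas, L. A. Croquevielle, R. Jayaram, C. Riveros. #NFA admits an FPRAS: efficient enumeration, counting, and uniform generation for logspace classes. *Journal of the ACM*, 2021.
6. J. R. Bitner, G. Ehrlich, E. M. Reingold. Efficient generation of the binary reflected Gray code and its applications. *Communications of the ACM*, 1976.
7. S. Bova, F. Capelli, S. Mengel, F. Slivovsky. Knowledge compilation meets communication complexity. *IJCAI*, 2016.
8. F. Capelli, Y. Strozecki. Enumerating models of DNF faster: breaking the dependency on the formula size. *Discrete Applied Mathematics*, 2021. arXiv:1810.04006.
9. F. Capelli, Y. Strozecki. Geometric amortization of enumeration algorithms. *STACS*, 2023. Extended as *From amortized to worst case delay in enumeration algorithms*, arXiv:2108.10208.
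10. S. Chakraborty, K. S. Meel, M. Y. Vardi. Algorithmic improvements in approximate counting for probabilistic inference: from linear to logarithmic SAT calls. *IJCAI*, 2016.
11. M. Cheraghchi, P. Indyk. Nearly optimal deterministic algorithm for sparse Walsh–Hadamard transform. *SODA*, 2016.
12. D. Coppersmith. Rapid multiplication of rectangular matrices. *SIAM Journal on Computing*, 1982.
13. N. Francis, V. Marsault. Enumerating regular languages in radix order: revisiting the Ackerman–Shallit algorithm. arXiv:2310.13309, 2023.
14. R. C. Read, R. E. Tarjan. Bounds on backtrack algorithms for listing cycles, paths, and spanning trees. *Networks*, 1975.
15. Y. Strozecki. Enumeration complexity: incremental time, delay and space. arXiv:2309.17042, 2023.
16. T. Uno. Two general methods to reduce delay and change of enumeration algorithms. NII technical report, 2003.
17. R. Williams. New algorithms and lower bounds for circuits with linear threshold gates. *STOC*, 2014. arXiv:1401.2444.

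## A Proof of Lemma 4.1

It suffices to find, in time and memory $O(t\ell)$, a linear form $x\mapsto a\cdot x$ that separates at least half of the pairs. We then split each set according to the value of this form and repeat, $d$ times in all. The $d$ forms are the coordinates of $h$.

The *type* of a pair $\{x,x'\}$ is the largest $k$ such that $x_k\ne x'_k$. For a pair of type $k$ we have
$$a\cdot(x+x')=a_k+\sum_{i<k}a_i(x_i+x'_i).$$
Once $a_1,\dots,a_{k-1}$ are fixed, exactly one value of $a_k$ separates this pair, whatever the later choices. For $k=1,\dots,\ell$, we choose a value of $a_k$ that separates at least half of the pairs of type $k$.

It remains to make each choice in time $O(t)$. Beforehand, we radix sort each set by the key $(x_\ell,\dots,x_1)$ and record the types of adjacent elements, in time $O(t\ell)$. At step $k$, the vectors of a set that agree on all coordinates greater than $k$ form a run, and the recorded types give all runs in time $O(t)$. The pairs of type $k$ are those that lie in one run and differ at coordinate $k$.

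We maintain $\pi(x)=\sum_{i<k}a_ix_i$ for every vector. In a run, let $n_{bc}$ count the vectors with $x_k=b$ and $\pi(x)=c$. The choice $a_k=0$ separates $n_{00}n_{11}+n_{01}n_{10}$ pairs of type $k$ in this run, and the choice $a_k=1$ separates the other $n_{00}n_{10}+n_{01}n_{11}$. We sum over all runs and take the better choice. ∎

## B Proof of Lemma 7.4

**Trimming.** We determine bottom-up which gates denote the empty set. If $S=\emptyset$, we are done. Otherwise we delete these gates, and a union gate left with one input uses it twice. We also delete the gates that no longer lead to the output. Now $|S_g|\le|S_f|$ whenever $g$ is an input of $f$.

**Rare gates.** Call $g$ *rare* if $|S_g|\le\tau^2$ and *frequent* otherwise. We classify the gates bottom-up, and list $S_g$ for every rare gate. Input gates are rare, and a gate with a frequent input is frequent. For a union of rare gates, we merge the two lists by radix sorting. For a product of rare gates, we multiply the two sizes and build the list only if the gate is rare. Each gate costs $O(n\tau^2)$.

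If the output gate is rare, one rectangle suffices: $B=S$, and $A$ consists of the empty assignment. Assume now that it is frequent.

**Contexts.** For each frequent gate $g$, we define top-down a nonempty set $O_g$ of assignments of the variables outside $X_g$, such that
$$O_g\times S_g\subseteq S.\tag{1}$$
This implies $|O_g|<\tau$ and $|S_g|\le\tau^3$.

For the output gate, $O_g$ consists of the empty assignment. For any other frequent gate $g$, every gate $f$ having $g$ as an input is frequent. We let $O_g$ be the union of the following contributions:

- $O_f$, if $f$ is a union gate;
- $O_f\times S_{g'}$, if $f$ is the product of $g$ and $g'$.

In the second case $|S_{g'}|=|S_f|/|S_g|<\tau$, so $g'$ is rare and its list is available. Property (1) passes from $f$ to $g$ in both cases. Each contribution is a subset of $O_g$, so all contexts are computed in time $O(Mn\tau)$.

**Rectangles.** We create rectangles at a frequent gate $f$ in two situations.

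- If $f$ is a union gate, we take $O_f\times S_g$ for each rare input $g$.
- If $f$ is the product of two rare gates $g$ and $g'$ with $|S_g|\ge|S_{g'}|$, we take $(O_f\times S_{g'})\times S_g$.

This gives at most $2M$ rectangles. Each has the scope of its gate $g$ and lies in $S$ by (1). In the first situation, both sides have size at most $\tau^2$. In the second, $|S_g|^2\ge|S_f|>\tau^2$, so $\tau<|S_g|\le\tau^2$, and the other side has size at most $|S|/|S_g|<\tau^2$. The rectangles are thus written in time $O(Mn\tau^2)$.

**Covering.** Let $x\in S$. Starting from the output gate, we walk down through frequent gates $f$ while maintaining $x\in O_f\times S_f$.

At a union gate, choose an input whose set contains the restriction of $x$ to $X_f$. If this input is rare, then $x$ is covered. Otherwise we move to it.

At a product gate, $x$ is covered if both inputs are rare. Otherwise we move to the frequent input.

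The definition of the contexts preserves the invariant. The circuit is acyclic and its input gates are rare, so the walk ends with $x$ covered. ∎

## C Proof of Corollary 7.3

**Automata and grammars.** An automaton can be written as a right-linear grammar, and any grammar can be put in Chomsky normal form in polynomial time. We may assume $\ell\ge2$ and $|\Sigma|\ge2$. Encode each letter on $\lceil\log_2|\Sigma|\rceil$ bits, and let $n=\ell\lceil\log_2|\Sigma|\rceil$.

Consider a nonterminal $N$ and positions $i\le j$ such that $N$ derives some word of length $j-i+1$. We create a gate $(N,i,j)$ denoting the codes of these words, placed on the bits of positions $i$ to $j$.

- If $i=j$, it is a union over the rules $N\to a$. The code of $a$ is built as a left-to-right product of input gates.
- If $i<j$, it is the union of the products $(N',i,u)\times(N'',u+1,j)$, over the rules $N\to N'N''$ and the positions $i\le u<j$ for which both gates exist.

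The output is the gate of the start symbol on positions $1$ to $\ell$. If this gate does not exist, there is nothing to list. After unions are made binary, the circuit has polynomial size and all its scopes are intervals. So $\sigma\le n^2$, and Theorem 7.2 applies.

**Structured DNNF.** Such a circuit has literals as inputs and binary $\wedge$- and $\vee$-gates. It comes with a full binary tree whose leaves are the variables. For each $\wedge$-gate, some tree node has the variables of one input below its first child, and those of the other input below its second child. Constants, if allowed, are first propagated away.

For each tree node $u$, we build a gate denoting all assignments of the variables below $u$. Then, for each gate $g$ whose variables are all below $u$, we build a gate $(g,u)$ denoting the assignments of the variables below $u$ that satisfy $g$.

- If the variables of $g$ are all below one child $u'$ of $u$, we take the product of $(g,u')$ with all assignments of the other child.
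- Otherwise, a literal becomes an input gate, and $g_1\vee g_2$ becomes the union of $(g_1,u)$ and $(g_2,u)$. A gate $g_1\wedge g_2$ must be split by $u$ itself, and it becomes the product of the gates for $g_1$ and $g_2$ at the two children of $u$.

The output is the pair formed by the original output gate and the root of the tree. The circuit has polynomial size and at most $2n-1$ scopes, so Theorem 7.2 applies again. ∎
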